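\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sB}{\mathscr B}
\newcommand{\sK}{\mathscr K}
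\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}

\title[Stable bundles on threefolds]{Stable bundles of rank two\\
on projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic existence theorem for stable vector bundles of rank $2$ on an arbitrary smooth complex projective threefold with polarization $h$. The determinant can be prescribed, and so can the second Chern class in the Chow group, up to adding any large multiple of $h^2$ which respects the Riemann--Roch congruence. One can also prescribe the topological type, with the second Chern class ranging in a cone of full dimension. In Picard number $1$ it follows that, up to twists and with finitely many exceptions, a topological bundle of rank $2$ has a stable algebraic structure if and only if its Chern classes are algebraic and satisfy the Bogomolov inequality.
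\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth connected projective threefold over $\bC$, with canonical class $K_X$ and ample class $h$. A vector bundle $\cE$ of rank $2$ on $X$ is {\sl $\mu$--stable} if $2Dh^2<c_1(\cE)h^2$ whenever there is a non--zero map $\cO_X(D)\to\cE$. The first question about the moduli spaces of these bundles is when they are non--empty: which Chern classes, and which topological types, do $\mu$--stable bundles of rank $2$ have?

Three conditions are necessary. The Chern classes are algebraic. They satisfy the Bogomolov inequality
\begin{equation}
\label{Bogomolov}
\big(4c_2(\cE)-c_1(\cE)^2\big)h\ge0.
\end{equation}
Finally, if $\det(\cE)\cong\cO_X(L)$, the Riemann--Roch formula reads
\begin{equation}
\label{RR}
\chi(\cE)=\chi(\cO_X)+\chi(\cO_X(L))+\frac12(K_X-L)c_2(\cE),
\end{equation}
so that $(K_X+L)c_2(\cE)$ is even.

On a surface, $\mu$--stable bundles of rank $2$ with given determinant exist as soon as $c_2$ is large: see \cite{Ta,Gi} and \cite[Section 5.1]{H--L}. In higher dimension Maruyama \cite{Ma} constructed stable bundles with $c_2$ of large degree, but of rank at least the dimension. On a threefold the rank $2$ lies below this bound, and the constructions used on surfaces give sheaves which in general are not locally free.

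On $\bP^3$, Atiyah and Rees \cite{A--R} classified the topological bundles of rank $2$, which are not always determined by their Chern classes, and showed that they are all algebraic. Hartshorne \cite{Ha} determined the types containing a stable bundle. Many existence results are available on other special threefolds, for instance for instanton bundles on Fano and toric threefolds (see \cite{Fa,G--M}). On an arbitrary threefold, B\u anic\u a and Putinar \cite{B--P} proved that every topological bundle with algebraic Chern classes has an algebraic structure. Their theorem says nothing about stability. To our knowledge, no analogue of the existence theorem for surfaces was known in this generality.

The aim of this paper is to prove such an analogue. In Section \ref{sChow} we obtain the following statement, where $\CH^2(X)$ is the group of $1$--cycles modulo rational equivalence.

\begin{theorem}
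\label{tChow}
Let $X$ be a smooth projective threefold with ample class $h$.

For each $L\in\Pic(X)$ and $\gamma\in\CH^2(X)$ there is an integer $k_0$ such that the following assertions are equivalent for every integer $k\ge k_0$.
\begin{enumerate}
\item There is a $\mu$--stable bundle $\cE$ of rank $2$ with $\det(\cE)\cong\cO_X(L)$ and $c_2(\cE)=\gamma+kh^2$ in $\CH^2(X)$.
\item The number $(K_X+L)(\gamma+kh^2)$ is even.
\end{enumerate}
\end{theorem}

If we work in cohomology, then we can let $c_2$ grow in other directions and we can also fix the topological type. The directions we allow are the following ones.

\begin{definition}
\label{dFree}
An irreducible family of smooth connected curves in $X$ is {\sl base--point--free} if for every curve $Z\subseteq X$, possibly reducible, some member of the family is disjoint from $Z$.

We denote by $\sB(X)$ the interior of the convex cone spanned in $N_1(X)_\bR$ by the classes of the members of base--point--free families.
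\end{definition}

This is a variant of the base--point--free cone of \cite{F--L}. The smooth complete intersections of divisors in two very ample linear systems form a base--point--free family. Thus, by the hard Lefschetz theorem, $\sB(X)$ contains every product of two ample classes. In Section \ref{sTopological} we prove our main result.

\begin{theorem}
\label{tTopological}
Let $X$ be a smooth projective threefold with ample class $h$. Fix $L\in\Pic(X)$ and a closed cone $\sK\subseteq\sB(X)\cup\{0\}$.

Consider the topological complex bundles $\cW$ of rank $2$ such that $c_1(\cW)$ is the class of $L$ and $c_2(\cW)\in H^4(X,\bZ)$ is an algebraic class lying in $\sK$. All but finitely many of them carry a $\mu$--stable algebraic structure with determinant $\cO_X(L)$.
\end{theorem}

When the Picard number $\varrho_X$ is $1$, this answers the initial question up to a finite set.

\begin{corollary}
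\label{cRankOne}
Let $X$ be a smooth projective threefold with $\varrho_X=1$.

With finitely many exceptions up to twisting by line bundles, a topological bundle of rank $2$ on $X$ carries a $\mu$--stable algebraic structure if and only if its Chern classes are algebraic and satisfy Inequality \eqref{Bogomolov}.
\end{corollary}

By \cite{U--Y} these bundles carry irreducible Hermitian Yang--Mills connections, so we obtain a counterpart on threefolds of the existence theorem of Taubes \cite{Ta}. For example, the group $H^4(X,\bZ)$ of a smooth quintic threefold is generated by the class of a line. Hence every $SU(2)$--bundle on it whose $c_2$ has large enough degree carries such a connection.

The control of $c_2$ in the Chow group has the following consequence, which we prove in Section \ref{sModuli}. It applies to the very general quintic threefold by \cite{Gr}.

\begin{corollary}
\label{cComponents}
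Let $X$ be a smooth projective threefold whose Griffiths group of $1$--cycles is infinite.

In the moduli space of semistable sheaves of rank $2$ with Chern classes $(0,2kh^2,0)$, the number of connected components containing a $\mu$--stable bundle tends to infinity with $k$.
\end{corollary}

We now describe the method. Applying the Serre correspondence to more and more disjoint members of a family of curves is a classical way to raise $c_2$: see \cite[Section 3]{Ha} for lines and conics in $\bP^3$, and \cite{A--C--G} for conics in Fano threefolds. An arbitrary threefold need not contain a suitable family of subcanonical curves. The multiple structures of Ferrand \cite{Fe} and B\u anic\u a--Forster \cite{B--F}, recalled in Section \ref{sMultiple}, make every smooth curve subcanonical, but the resulting bundle $\cF$ is very unstable.

In Section \ref{sStable} we add to $\cF$ a fixed bundle $\cA$ of rank $2$ and we take the symplectic reduction of $\cA\oplus\cF$ by a general section of a twist. For sums of line bundles on $\bP^3$ this is the monad of a generalized null correlation bundle (see \cite{Ei}). Our main point is that, if all the curves lie on a fixed surface, then a twist {\sl independent of the number of curves} makes the reduction both locally free and stable. So stability costs a constant contribution to $c_2$.

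We do not determine the finite exceptional sets, and Theorem \ref{tTopological} makes no assertion about classes outside $\sB(X)$ (but see Remark \ref{rFibred}).

\section{General results}
\label{sGeneral}
From now on $L\in\Pic(X)$ is fixed. We use additive notation for line bundles, and we keep the same symbols for their restrictions to curves. We will need the following two theorems.

\begin{theorem}[Serre correspondence, see \cite{Ar}]
\label{tSerre}
Let $Y\subseteq X$ be a locally complete intersection curve. If $\det(\cN_{Y\vert X})\cong\cO_Y(D)$ for some $D\in\Pic(X)$ with $h^2\big(\cO_X(-D)\big)=0$, then $Y$ is the zero scheme of a section of a rank $2$ bundle with determinant $\cO_X(D)$.
\end{theorem}

\begin{theorem}[\cite{B--P}]
\label{tBP}
A topological complex bundle of rank $2$ on a smooth projective threefold has an algebraic structure if and only if its Chern classes are algebraic.
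\end{theorem}

A {\sl symplectic bundle} will mean a vector bundle with a non--degenerate alternating form taking values in $\cO(L)$. It is algebraic unless we call it topological, and direct sums of symplectic bundles are orthogonal. In rank $2$ the form is just an isomorphism of the determinant with $\cO(L)$. The basic example is
$$
\cH(D):=\cO(D)\oplus\cO(L-D).
$$

Let $\cG$ be a symplectic bundle of rank $4$, let $M$ be a divisor class, and let $\sigma\in H^0\big(\cG(M)\big)$ be nowhere zero. The section $\sigma$ and the pairing with $\sigma$ define a monad
\begin{equation}
\label{Monad}
0\longrightarrow\cO(-M)\longrightarrow\cG\longrightarrow\cO(L+M)\longrightarrow0.
\end{equation}
Its cohomology $\cG_\sigma$ is a symplectic bundle of rank $2$, which we call the {\sl reduction} of $\cG$ by $\sigma$. A continuous complement of $\sigma^\perp$ spans with $\sigma$ a non--degenerate subbundle, whence an isomorphism of topological symplectic bundles
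\begin{equation}
\label{Splitting}
\cG\cong\cG_\sigma\oplus\cH(-M).
\end{equation}
If $\cG=\cA\oplus\cF$ with $\cA$ and $\cF$ of rank $2$ on $X$, then Monad \eqref{Monad} yields the equality
\begin{equation}
\label{ChernReduction}
c_2(\cG_\sigma)=c_2(\cA)+c_2(\cF)+M(L+M)
\end{equation}
in $\CH^2(X)$.

\begin{lemma}
\label{lTopological}
The following assertions hold for topological symplectic bundles on $X$.
\begin{enumerate}
\item If $\cF$ has rank $2$ and $\cG$ has rank $4$, then $\cG\cong\cA\oplus\cF$ for some $\cA$, which is unique up to isomorphism.
\item There are finitely many isomorphism classes of rank $2$ with a given $c_2\in H^4(X,\bZ)$.
\item If $\cA$ has rank $2$ and $c_2(\cA)$ is algebraic, then $\cA$ is isomorphic to an algebraic symplectic bundle.
\end{enumerate}
\end{lemma}
\begin{proof}
The embeddings $\cF\to\cG$ preserving the forms are the sections of a bundle with fibre $Sp_4(\bC)/Sp_2(\bC)$, which is homotopy equivalent to $S^7$. Since $X$ has real dimension $6$, such sections exist and are all homotopic. Homotopic embeddings have isomorphic orthogonal complements, and (1) follows.

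The bundles in (2) correspond to the liftings of the classifying map of $L$ along $BU(2)\to BU(1)$. The fibre $BSU(2)$ is $3$--connected, with $\pi_4\cong\bZ$ and $\pi_5\cong\pi_6\cong\bZ/2$. The primary difference of two liftings is, up to sign, the difference of their second Chern classes. The remaining obstruction groups are finite, and (2) follows.

In (3), Theorem \ref{tBP} gives an algebraic bundle $\cA'$ and a continuous isomorphism $\varphi\colon\cA\to\cA'$. The group $\Pic^0(X)$ is divisible, so after a twist by one of its elements we can assume that $\cA'$ is symplectic. Then $\varphi$ multiplies the form by a continuous function $g\colon X\to\bC^*$. The square roots of $g^{-1}$ form an unramified double cover of $X$. This cover defines an algebraic line bundle $\eta$ with an isomorphism $\eta^2\cong\cO_X$, and a continuous section $w$ of $\eta$ with $w^2=g^{-1}$. The map $\varphi\otimes w\colon\cA\to\cA'\otimes\eta$ preserves the forms.
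\end{proof}

The next lemma is a form of Kleiman's smoothing of cycles \cite{Kl}.

\begin{lemma}
\label{lSmooth}
Let $h$ be very ample, let $\gamma\in\CH^2(X)$ and let $Z\subseteq X$ be a curve, possibly empty.

There is a smooth connected curve $C\subseteq X$ disjoint from $Z$ such that $[C]\in\gamma+2\bZ h^2$.
\end{lemma}
\begin{proof}
If $W\subseteq X$ is an integral curve, then $c_1(\cO_W)=0$ and $c_2(\cO_W)=-[W]$. Thus there are vector bundles $\cV_1,\cV_2$ such that $[\cV_1]-[\cV_2]\in K_0(X)$ has $c_1=0$ and $c_2=\gamma$. Adding trivial summands to both we can assume that $\cV_1$ has rank at least $2$. Let $\cV_3$ be the kernel of a surjection $\cO_X(-2ah)^{\oplus N}\to\cV_2$, and let $r$ be the rank of
$$
\cV:=(\cV_1\oplus\cV_3)(2bh).
$$
Then $c_2(\cV)\in\gamma+4\bZ h^2$.

For $b\gg0$ the bundle $\cV$ is globally generated and $c_2(\cV)h>0$. Hence $r-1$ general sections of $\cV$ are dependent along a curve $C$ of class $c_2(\cV)$ which misses $Z$. The curve is smooth, because the next degeneracy locus has expected codimension $6$. We have an exact sequence
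$$
0\longrightarrow\det(\cV^\vee)^{\oplus r-1}\longrightarrow\cV\otimes\det(\cV^\vee)\longrightarrow\cI_{C\vert X}\longrightarrow0.
$$
For $b\gg0$ the first two terms have no cohomology in degree at most $2$, by Serre duality and Serre vanishing. Thus $h^1\big(\cI_{C\vert X}\big)=0$ and $C$ is connected.
\end{proof}

\section{Bundles associated to multiple curves}
\label{sMultiple}
In this section and in the next one we assume that $h$ and $h-L$ are very ample. This can be achieved by replacing $h$ with a multiple, which does not affect $\mu$--stability.

The multiple structures below are the ones of \cite{Fe,B--F}. We include their construction because we need the bound on $t$ to be uniform in families.

\begin{lemma}
\label{lMultiple}
Let $C\subseteq X$ be a smooth connected curve and let $e\in\{2,3\}$. If $e=3$, assume that $(K_X+L)C$ is even.

There is an integer $t_0$, depending on $C$ only through its genus and numerical class, with the following property. For each $t\ge t_0$ there is a locally complete intersection curve $Y$ with cycle $eC$ such that $\cI_{C\vert X}^e\subseteq\cI_{Y\vert X}$ and
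$$
\det(\cN_{Y\vert X})\cong\cO_Y(L-2th).
$$
\end{lemma}
\begin{proof}
Set $\cI:=\cI_{C\vert X}$ and $\cN:=\cN_{C\vert X}$. Since $\deg(\cN)=2g(C)-2-K_XC$, the parity hypothesis allows us to choose $\cL\in\Pic(C)$ with
$$
\cL^{e-1}\cong\det(\cN)(2th-L).
$$
Fix $a$ such that $T_X(ah)$, hence its quotient $\cN(ah)$, is globally generated. We choose $t_0$ so that, for degree reasons, $\cL(-ah)$ is globally generated and
\begin{equation}
\label{VanishingL}
h^1\big(\cL\big)=h^1\big(\cL^2\big)=h^1\big(\cL^3\otimes\det(\cN)\big)=0
\end{equation}
for all $t\ge t_0$.

The bundle $\cN\otimes\cL$ is then globally generated of rank $2$ on a curve, so it has a nowhere zero section. We obtain a surjection $\cN^\vee\to\cL$ with kernel $\cK\cong\det(\cN^\vee)\otimes\cL^{-1}$. Let $\cI_2$ be the kernel of the composite $\cI\to\cN^\vee\to\cL$. Locally $\cI=(u,v)$ and $\cI_2=(u,v^2)$. The exact sequence
$$
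0\longrightarrow\cL^2\longrightarrow\cI_2/\cI\cI_2\longrightarrow\cK\longrightarrow0
$$
splits by Equalities \eqref{VanishingL}. Let $\cI_3$ be the kernel of the map $\cI_2\to\cL^2$ given by a splitting. After adding to $u$ a multiple of $v^2$ we have locally $\cI_3=(u,v^3)$.

Let $Y$ be defined by $\cI_e$. The local equations show that $\cI_e/\cI\cI_e$ is an extension of $\cK$ by $\cL^e$. Thus
$$
\det(\cN_{Y\vert X})\otimes\cO_C\cong\det(\cN)\otimes\cL^{1-e}\cong\cO_C(L-2th).
$$
Finally, $Y$ is obtained from $C$ by successive square--zero extensions with ideals $\cL,\dots,\cL^{e-1}$. Hence $\Pic(Y)\to\Pic(C)$ is injective, again by Equalities \eqref{VanishingL}.
\end{proof}

Set $T:=th$ and assume that $h^2\big(\cO_X(2T-L)\big)=0$, which holds for $t\gg0$. Let $Y$ be a disjoint union of curves as in Lemma \ref{lMultiple}, all for the same $t$. Theorem \ref{tSerre} gives a symplectic bundle $\cF$ of rank $2$ and an exact sequence
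\begin{equation}
\label{seqSerre}
0\longrightarrow\cO_X(T)\longrightarrow\cF\longrightarrow\cI_{Y\vert X}(L-T)\longrightarrow0.
\end{equation}
In $\CH^2(X)$ we have
\begin{equation}
\label{ChernSerre}
c_2(\cF)=[Y]+thL-t^2h^2.
\end{equation}

As a first application we get a substitute for Theorem \ref{tBP} in the Chow group.

\begin{proposition}
\label{pUnstable}
Let $\gamma\in\CH^2(X)$ be such that $(K_X+L)\gamma$ is even.

There is a symplectic bundle $\cA$ of rank $2$ with $c_2(\cA)\in\gamma+2\bZ h^2$.
\end{proposition}
\begin{proof}
Lemma \ref{lSmooth} gives disjoint smooth connected curves $C$ and $C'$ with classes in $\gamma+2\bZ h^2$ and $-\gamma+2\bZ h^2$ respectively. In particular $(K_X+L)C$ is even.

Choose an even $t\gg0$ such that Lemma \ref{lMultiple} applies to $C$ with $e=3$, and with $e=2$ to $C'$ and to all the smooth complete intersections of divisors in $\vert h\vert$ and $\vert h-L\vert$. Let $Y$ be the disjoint union of a triple structure on $C$, a double structure on $C'$, and double structures on $t/2$ general complete intersections of this type. By Equality \eqref{ChernSerre} the corresponding bundle has second Chern class
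$$
3[C]+2[C']+th(h-L)+thL-t^2h^2=3[C]+2[C']+(t-t^2)h^2,
$$
which lies in $\gamma+2\bZ h^2$.
\end{proof}

\section{Construction of stable bundles}
\label{sStable}
We first describe the reductions of a split bundle on a curve.

\begin{lemma}
\label{lCurve}
Let $\Gamma$ be a smooth connected projective curve. Let $L,T,M\in\Pic(\Gamma)$ satisfy $h^1\big(\cO_\Gamma(2T-L)\big)=0$. Set $\cU:=\cO_\Gamma(T)^{\oplus2}$ and
$$
\cG:=\cH(T)\oplus\cH(T)=\cU\oplus\cU^\vee(L).
$$
Fix a nowhere zero section $p$ of $\cU^\vee(L+M)$.

If $\cV$ is a rank $2$ bundle with determinant $\cO_\Gamma(L)$ and $\cV(L+M-2T)$ is globally generated, then there is $u\in H^0\big(\cU(M)\big)$ such that $\cG_{(u,p)}\cong\cV$.
\end{lemma}
\begin{proof}
The kernel of the surjection $p\colon\cU\to\cO_\Gamma(L+M)$ is $\cK\cong\cO_\Gamma(2T-L-M)$. The orthogonal of $(0,p)$ is $\cK\oplus\cU^\vee(L)$, hence
$$
\cG_{(0,p)}\cong\cK\oplus\cK^{-1}(L).
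$$

Let $\cS:=(S^2\cU)(-L)$ be the bundle of symmetric maps $\cU^\vee(L)\to\cU$. A local section $\varphi$ of $\cS$ defines the symplectic automorphism $g_\varphi(a,b):=(a+\varphi(b),b)$ of $\cG$. Using a local frame of $\cU$ whose first vector spans $\cK$, one sees that $\varphi\mapsto\varphi(p)$ gives an exact sequence
\begin{equation}
\label{seqSymmetric}
0\longrightarrow\cK^2(-L)\longrightarrow\cS\longrightarrow\cU(M)\longrightarrow0.
\end{equation}

Given $u\in H^0\big(\cU(M)\big)$, choose liftings $\varphi_i$ of $u$ on the sets of an open cover of $\Gamma$. Since $g_{\varphi_i}(0,p)=(u,p)$, the $g_{\varphi_i}$ induce local isomorphisms $\cG_{(0,p)}\to\cG_{(u,p)}$. On overlaps they differ by the unipotent automorphisms of $\cK\oplus\cK^{-1}(L)$ with off--diagonal entries $\varphi_j-\varphi_i\in\cK^2(-L)$. It follows that $\cG_{(u,p)}$ is an extension of $\cK^{-1}(L)$ by $\cK$. Up to sign, its class is the image of $u$ under the connecting map
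$$
\partial\colon H^0\big(\cU(M)\big)\longrightarrow H^1\big(\cK^2(-L)\big)
$$
of Sequence \eqref{seqSymmetric}.

We have $\cS\cong\cO_\Gamma(2T-L)^{\oplus3}$, so $h^1\big(\cS\big)=0$ and $\partial$ is surjective. Thus every extension of $\cK^{-1}(L)$ by $\cK$ occurs. The bundle $\cV$ is one of them, because $\cV\otimes\cK^{-1}$ is globally generated and therefore has a nowhere zero section.
\end{proof}

We will take our curves from families of the following kind.

\begin{definition}
A {\sl disjoint system} on $X$ is a finite list of families of smooth connected curves in $X$, parameterized by irreducible curves $\Lambda_1,\dots,\Lambda_r$, such that for all $i,j$ (possibly equal) some member of $\Lambda_i$ is disjoint from some member of $\Lambda_j$.
\end{definition}

Disjointness is an open condition on the irreducible variety $\Lambda_i\times\Lambda_j$. So any finite number of general members of the families of a disjoint system are pairwise disjoint.

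\begin{remark}
\label{rAdd}
A disjoint system, possibly empty, can be enlarged by a subfamily of any given base--point--free family. Indeed, pick one member of each $\Lambda_j$. The base--point--free family has two members which are disjoint from these curves and from each other. It suffices to take an irreducible curve through the two corresponding points of the parameter space.
\end{remark}

The results stated in the Introduction will be deduced from the next theorem.

\begin{theorem}
\label{tUniform}
Let $\cA_1,\dots,\cA_s$ be symplectic bundles of rank $2$ on $X$, and let $\Lambda_1,\dots,\Lambda_r$ be a disjoint system.

There are $M\in\Pic(X)$ and an even integer $n$ with the following property. For all integers $k_1,\dots,k_r\ge0$ there are a disjoint union $Z$ of curves, consisting of $k_j$ members of $\Lambda_j$ for each $j$, and a symplectic bundle $\cF$ of rank $2$ such that:
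\begin{enumerate}
\item $c_2(\cF)+M(L+M)=nh^2+2[Z]$ in $\CH^2(X)$;
\item for each $i$, a general section $\sigma$ of $(\cA_i\oplus\cF)(M)$ is nowhere zero and the reduction $(\cA_i\oplus\cF)_\sigma$ is $\mu$--stable.
\end{enumerate}
\end{theorem}

The order of the choices matters, so we collect them in a construction.

\begin{construction}
\label{conStable}
By Remark \ref{rAdd} we can enlarge the system with a family $\Lambda_0$ of complete intersections of divisors in $\vert h\vert$ and $\vert h-L\vert$. The $\Lambda_j$ have dimension $1$, so all their members lie on one effective divisor. Let $\Sigma$ be twice that divisor, and let $f\in H^0\big(\cO_X(\Sigma)\big)$ be its equation.

Let $\Gamma$ be the complete intersection of two general divisors in $\vert bh\vert$, where $b$ is so large that $g(\Gamma)\ge2$. Then $\Gamma\not\subseteq\Sigma$, and $\Gamma$ misses the general member of each $\Lambda_j$. Fix a stable bundle $\cV$ of rank $2$ on $\Gamma$ with determinant $\cO_\Gamma(L)$.

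Next choose an even $t>0$ such that, for $T:=th$:
\begin{itemize}
\item[(T1)] Lemma \ref{lMultiple} with $e=2$ applies to every member of $\Lambda_0,\dots,\Lambda_r$, and $h^2\big(\cO_X(2T-L)\big)=0$;
\item[(T2)] $h^1\big(\cO_\Gamma(2T-L)\big)=0$, and each $\cA_i(T-L)\otimes\cO_\Gamma$ is globally generated.
\end{itemize}
Then choose an even $m>0$ such that, for $M:=mh$ and for each $i$:
\begin{itemize}
\item[(M1)] $\cA_i(M)$, $\cO_X(M+T)$ and $\cO_X(M+L-T-\Sigma)$ are globally generated, and $h^1\big(\cO_X(M+T)\big)=0$;
\item[(M2)] every section of $\cA_i(M)$ or of $\cO_X(M+T)$ over $\Gamma$ extends to $X$;
\item[(M3)] $\cH(T)\otimes\cO_\Gamma(M)$ and $\cV(L+M-2T)$ are globally generated, and we have $h^1\big(\cH(T)\otimes\cO_\Gamma(M)\big)=0$.
\end{itemize}
These conditions hold for $m\gg t\gg0$. We set
$$
k_0:=\frac{t+m}2,\qquad n:=m^2-t^2+m+t.
$$

None of the above choices involves $k_1,\dots,k_r$. Given these integers, take $k_j$ general members of $\Lambda_j$ for $0\le j\le r$. They are disjoint from each other and from $\Gamma$. Let $Z$ be the union of those with $j\ge1$. Let $Y$ be the union of double structures as in Lemma \ref{lMultiple} on all of them, and let $\cF$ be the corresponding bundle in Sequence \eqref{seqSerre}. By the choice of $\Sigma$ we have $f\in H^0\big(\cI_{Y\vert X}(\Sigma)\big)$.
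\end{construction}

\medbreak
\noindent{\it Proof of Theorem \ref{tUniform}.}
We use Construction \ref{conStable}. The integer $n$ is even, and $[Y]=2[Z]+(t+m)h(h-L)$. Assertion (1) follows from Equality \eqref{ChernSerre}.

We now fix $\cA:=\cA_i$ and set $\cG:=\cA\oplus\cF$. We first show that a general section of $\cG(M)$ is nowhere zero.

By (M1), every section of $\cI_{Y\vert X}(M+L-T)$ lifts to $\cF(M)$. The multiples of $f$ among these sections generate $\cI_{Y\vert X}(M+L-T)$ outside $\Sigma$. Moreover $\cO_X(M+T)$ is globally generated, and it is a subbundle of $\cF(M)$ outside $Y$. Since $\cA(M)$ is globally generated too, the evaluation of $H^0\big(\cG(M)\big)$ at a point $x$ has rank at least
$$
\begin{cases}
4&\text{if $x\in X\setminus\Sigma$,}\\
3&\text{if $x\in\Sigma\setminus Y$,}\\
2&\text{if $x\in Y$.}
\end{cases}
$$
On each of the three strata this rank exceeds the dimension. Thus the set of pairs $(x,\sigma)$ with $\sigma(x)=0$ has dimension smaller than $h^0\big(\cG(M)\big)$, as required.

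Consider now the set $\Omega\subseteq H^0\big(\cG(M)\big)$ of sections $\sigma$ which have no zeros on $\Gamma$ and for which the reduction of $\cG\otimes\cO_\Gamma$ by $\sigma$ is stable. It is open, and we claim that it is non--empty.

Since $\Gamma\cap Y=\emptyset$, Sequence \eqref{seqSerre} and (T2) give an isomorphism of symplectic bundles $\cF\otimes\cO_\Gamma\cong\cH(T)\otimes\cO_\Gamma$. Accordingly, we write the restriction to $\Gamma$ of a section $\tau$ of $\cF(M)$ as
$$
(u_2,p_2)\in H^0\big(\cO_\Gamma(M+T)\big)\oplus H^0\big(\cO_\Gamma(M+L-T)\big).
$$
As $\Gamma\not\subseteq\Sigma$, we can choose $\tau$ with $p_2\ne0$. By (M2), adding to $\tau$ a section of $\cO_X(M+T)$ we can give $u_2$ any value without changing $p_2$. By (M3) there is $p_1\in H^0\big(\cO_\Gamma(M+L-T)\big)$ having no common zeros with $p_2$. We apply Lemma \ref{lCurve} with $p=(p_1,p_2)$, and we obtain
$$
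\alpha_0=(u_1,p_1)\in H^0\big(\cH(T)\otimes\cO_\Gamma(M)\big),\qquad\tau\in H^0\big(\cF(M)\big)
$$
such that the reduction of $(\cH(T)\oplus\cF)\otimes\cO_\Gamma$ by $(\alpha_0,\tau)$ is the stable bundle $\cV$.

It remains to replace $\cH(T)$ with $\cA$. By (T2) there is an exact sequence
$$
0\longrightarrow\cO_\Gamma(L-T)\longrightarrow\cA\otimes\cO_\Gamma\longrightarrow\cO_\Gamma(T)\longrightarrow0.
$$
Multiplying its class by $\lambda\in\bC$ we get a family of symplectic bundles $\cA^\lambda$ on $\Gamma$, with $\cA^0\cong\cH(T)\otimes\cO_\Gamma$ and $\cA^\lambda\cong\cA\otimes\cO_\Gamma$ for $\lambda\ne0$. After multiplication by scalars these isomorphisms preserve the forms. By the vanishing in (M3), $\alpha_0$ extends to a family of sections $\alpha_\lambda$ of $\cA^\lambda(M)$. For general $\lambda$ the section $(\alpha_\lambda,\tau)$ has no zeros on $\Gamma$ and gives a stable reduction, by openness. By (M2) the section $\alpha_\lambda$ is the restriction of some $\alpha\in H^0\big(\cA(M)\big)$. Then $(\alpha,\tau)\in\Omega$, and the claim is proved.

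Thus, for general $\sigma$, the reduction $\cE:=\cG_\sigma$ is a vector bundle on $X$ whose restriction to $\Gamma$ is stable. The same then holds on a general complete intersection $\Gamma'$ of two divisors in $\vert bh\vert$. A non--zero map $\cO_X(D)\to\cE$ remains non--zero on a general $\Gamma'$, hence $2D\Gamma'<L\Gamma'$. Since $\Gamma'$ has class $b^2h^2$, the bundle $\cE$ is $\mu$--stable.
\qed
\medbreak

\section{Chern classes of stable bundles}
\label{sChow}
We can now prove the first theorem stated in the Introduction.

\medbreak
\noindent{\it Proof of Theorem \ref{tChow}.}
Assertion (1) implies (2) by Equality \eqref{RR}.

For the converse, choose $d>0$ such that $H:=dh$ and $H-L$ are very ample. We apply the results of Sections \ref{sMultiple} and \ref{sStable} with $H$ in place of $h$. Assertion (2) depends only on the parity of $k$. So it suffices to fix an integer $0\le k'<2d^2$ satisfying (2), and to prove (1) for all large $k\equiv k'\pmod{2d^2}$.

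Proposition \ref{pUnstable} gives a symplectic bundle $\cA$ of rank $2$ with
$$
c_2(\cA)=\gamma+k'h^2+2aH^2
$$
for some $a\in\bZ$. By Remark \ref{rAdd} there is a disjoint system consisting of one family of complete intersections of two divisors in $\vert H\vert$. All its members have class $H^2$ in $\CH^2(X)$. By Theorem \ref{tUniform} and Equality \eqref{ChernReduction}, there is an even $n$ such that for every $k_1\ge0$ we have a $\mu$--stable bundle $\cE$ of rank $2$ with $\det(\cE)\cong\cO_X(L)$ and
$$
c_2(\cE)=\gamma+\big(k'+(2a+n+2k_1)d^2\big)h^2.
$$
The coefficient of $h^2$ takes every large value congruent to $k'$ modulo $2d^2$.
\qed
\medbreak

\section{Topological types of stable bundles}
\label{sTopological}
Let $A(X)\subseteq H^4(X,\bZ)$ be the subgroup of algebraic classes. It is finitely generated. Moreover $A(X)\otimes\bR=N_1(X)_\bR$, because numerical and homological equivalence agree for $1$--cycles with rational coefficients.

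\medbreak
\noindent{\it Proof of Theorem \ref{tTopological}.}
We can assume that $h$ and $h-L$ are very ample. The intersection of $\sK$ with a sphere is compact. Thus there are finitely many base--point--free families whose classes $z_1,\dots,z_r\in A(X)$ span a convex cone containing $\sK\setminus\{0\}$ in its interior. We can assume that the $z_j$ span $N_1(X)_\bR$ and that $z_1=h^2$. By Remark \ref{rAdd} there is a disjoint system $\Lambda_1,\dots,\Lambda_r$ such that the members of $\Lambda_j$ have class $z_j$.

The subgroup $A'\subseteq A(X)$ generated by $2z_1,\dots,2z_r$ has finite index. Let $R\subseteq A(X)$ be a set of representatives of the cosets. By Lemma \ref{lTopological} there are algebraic symplectic bundles $\cA_1,\dots,\cA_s$ which represent all the topological symplectic bundles of rank $2$ with $c_2\in R$. Let $M$ and $n$ be given by Theorem \ref{tUniform} for these data.

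We claim that all but finitely many $\beta\in A(X)$ lying in $\sK$ can be written as
\begin{equation}
\label{Semigroup}
\beta=\beta_0+nh^2+2\sum_{j=1}^rk_jz_j,\qquad\beta_0\in R,\quad k_j\in\bZ,\quad k_j\ge0.
\end{equation}
Only finitely many elements of $A'$ have image of the form $2\sum x_jz_j$ in $N_1(X)_\bR$ with $0\le x_j<1$. Write each of them as an integral combination of the $2z_j$, and let the integer $N$ bound the absolute values of all the coefficients used. Taking integer parts, we see that an element of $A'$ whose image is $2\sum x_jz_j$ with all $x_j\ge N$ is a non--negative integral combination of the $2z_j$.

Now let $\beta_0\in R$ represent the coset of $\beta$. Since $n$ is even, we have $\beta-\beta_0-nh^2\in A'$. If $\beta$ lies in $\sK$ and has large enough norm, then
$$
\beta-\beta_0-nh^2-2N\sum_{j=1}^r z_j
$$
lies in the cone spanned by the $z_j$, because the subtracted terms range in a finite set. This gives Equality \eqref{Semigroup}. The claim follows, as $A(X)$ has finitely many elements of bounded norm.

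By Lemma \ref{lTopological} the exceptional classes $\beta$ account for finitely many topological bundles. So let $\cW$ be a bundle as in the statement such that $\beta:=c_2(\cW)$ satisfies Equality \eqref{Semigroup}. We make $\cW$ a topological symplectic bundle by choosing an isomorphism of its determinant with $\cO_X(L)$. Let $\cF$ be the bundle given by Theorem \ref{tUniform} for $k_1,\dots,k_r$. By Lemma \ref{lTopological} there is a topological symplectic bundle $\cA$ such that
$$
\cW\oplus\cH(-M)\cong\cA\oplus\cF.
$$
Comparing Chern classes and using assertion (1) of Theorem \ref{tUniform} we obtain
$$
c_2(\cA)=\beta-c_2(\cF)-M(L+M)=\beta_0.
$$
Hence $\cA\cong\cA_i$ for some $i$. Let $\cE$ be the reduction of $\cA_i\oplus\cF$ by a general section of $(\cA_i\oplus\cF)(M)$. It is a $\mu$--stable algebraic bundle with determinant $\cO_X(L)$. By Isomorphism \eqref{Splitting} we have
$$
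\cE\oplus\cH(-M)\cong\cA_i\oplus\cF\cong\cW\oplus\cH(-M)
$$
as topological symplectic bundles. The uniqueness in assertion (1) of Lemma \ref{lTopological} shows that $\cE$ and $\cW$ are topologically isomorphic.
\qed
\medbreak

\noindent{\it Proof of Corollary \ref{cRankOne}.}
The conditions are always necessary. They are also invariant under twisting by algebraic line bundles, as is $\mu$--stability. The N\'eron--Severi group is finitely generated, so it suffices to consider finitely many values of $c_1$.

Fix one of them. Since $\varrho_X=1$, Theorem \ref{tTopological} applies with $\sK=\bR_{\ge0}h^2$. It covers all but finitely many of the bundles with algebraic $c_2$ such that $c_2h\ge0$. Inequality \eqref{Bogomolov} bounds $c_2h$ from below, so it leaves only finitely many further classes in $A(X)$. By Lemma \ref{lTopological} they correspond to finitely many topological bundles.
\qed
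\medbreak

\begin{remark}
\label{rFibred}
In the proof of Theorem \ref{tTopological} the base--point--free families serve only to produce a disjoint system. Let $S_1,\dots,S_q\subseteq X$ be distinct smooth surfaces, each fibred over a curve with connected fibres. Their general fibres form a disjoint system, because a general fibre of $S_i$ meets $S_j$ in a finite set when $i\ne j$. By Remark \ref{rAdd}, the theorem remains true if we add the classes of these fibres to the generators of the cone in Definition \ref{dFree}.

Thus $c_2$ need not be a movable class. For instance, if $X$ is the blow up of a threefold along a smooth connected curve, we can add the class of the fibres of the exceptional divisor.
\end{remark}

\section{Moduli spaces of stable bundles}
\label{sModuli}
Recall that the Griffiths group of $1$--cycles is the group of homologically trivial $1$--cycles modulo algebraic equivalence. For the construction of the moduli space of Gieseker semistable sheaves we refer to \cite[Chapter 4]{H--L}.

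\medbreak
\noindent{\it Proof of Corollary \ref{cComponents}.}
The class of $c_2$ modulo algebraic equivalence is constant in a flat family of sheaves over a smooth connected curve, hence over any connected base of finite type. It is also the same for $S$--equivalent sheaves. The moduli space is a good quotient of an open subset of a Quot scheme, so this class is constant on each of its connected components.

Given $N$, choose homologically trivial classes $\gamma_1,\dots,\gamma_N\in\CH^2(X)$, no two of which are algebraically equivalent. The numbers $K_X(\gamma_i+2kh^2)$ are even. Thus, for all large $k$, Theorem \ref{tChow} gives $\mu$--stable bundles $\cE_1,\dots,\cE_N$ of rank $2$ with trivial determinant and $c_2(\cE_i)=\gamma_i+2kh^2$. They have the same Chern classes in cohomology, and they lie in $N$ distinct connected components.
\qed
\medbreak

\begin{remark}
Each moduli space above is of finite type, so only finitely many classes modulo algebraic equivalence occur as $c_2$ of its points. Therefore, when the Griffiths group is infinite, the integer $k_0$ in Theorem \ref{tChow} cannot be bounded in terms of the cohomology class of $\gamma$. In particular, the finiteness of the exceptional set in Theorem \ref{tTopological} has no analogue in the Chow group of an arbitrary threefold.
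\end{remark}

\end{document}
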